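\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\Z{{\mathbb Z}}
\def\Pp{{\mathbb P}}
\def\Ee{{\mathbb E}}
\def\E{{\mathcal E}}
\def\C{{\mathcal C}}
\def\d{{\rm d}}
\def\one{{\bf 1}}

\title{Small Ball Estimates and Occupation Times for Jump Processes on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the simple random walk on any transient vertex-transitive graph spends an expected time $O(r^2)$ in a ball of radius $r$. For Cayley graphs this was conjectured by Lyons, Peres, Sun and Zheng. The bound follows from small ball estimates of optimal order, which hold also for non-symmetric processes with unbounded jumps. As further applications, we obtain the optimal volume bound for the wired spanning forest and an integral test for lower rate functions.
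\end{abstract}

\section{Introduction}

The simple random walk on $\Z^d$ lies at time $n$ in a given ball of radius $r\ge1$ with probability at most $C(r/\sqrt n)^d$. For $d\ge3$, the expected total time that it spends in the ball is therefore $O(r^2)$. The same is true on groups of polynomial growth, where it suffices to multiply the on-diagonal heat kernel bound by the volume of the ball. On groups of faster growth this product is in general too large to be of use at times of order $r^2$.

Lyons, Peres, Sun and Zheng \cite{LPSZ} conjectured that the conclusion survives: {\it on every transient Cayley graph, the expected occupation time of a ball of radius $r$ by a symmetric random walk of finite range is $O(r^2)$.} In this paper we prove the conjecture, and extend it to vertex-transitive graphs and to non-symmetric processes with unbounded jumps (Theorem \ref{thm:occ}). It is a consequence of Theorem \ref{thm:ball}. For the continuous time simple random walk $X$ on a transitive graph of degree $\Delta$ which does not have polynomial growth, that theorem gives
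\begin{equation}\label{eq:intro1}
\Pp_o(X_t\in B(o,r))\le C_D\left(\frac r{\sqrt t}\right)^D\quad\text{for every }D>0
\end{equation}
and
\begin{equation}\label{eq:intro2}
\limsup_{t\to\infty}\Pp_o\big(X_t\in B(o,\varepsilon\sqrt t)\big)\le 2\exp\left(-\frac1{8\Delta\varepsilon^2}\right).
\end{equation}
The order $\varepsilon^{-2}$ is attained on the lamplighter group. We also show that, on every infinite transitive graph, the tree of $o$ in the wired spanning forest has on average $O(r^4)$ vertices in $B(o,r)$. Finally, we extend the convergence half of the Dvoretzky--Erd\H os test \cite{DE} to all transient transitive graphs.

Our approach has a formal resemblance to that of Shiozawa and Wang \cite{SW}. They obtain the long time behavior of non-symmetric jump processes on ${\mathbb R}^d$ with no heat kernel estimate. Instead they apply the generator to the coordinates and to their products, and control the resulting martingales by the second moment of the jumping kernel. A graph has no preferred coordinates, so we use the translates of a single non-negative function. These coordinates have a drift, and they are selected by an extremal property: we take the most concentrated function for which the second moment of the jumps is at most a given level. The products of two coordinates are then competitors in the same extremal problem. Their second moment is at most twice as large, while they are far more concentrated unless the graph has polynomial growth. The last fact rests on the structure theory of approximate groups.

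Let us describe the earlier results. Lee and Peres \cite{LP} proved that the random walk on an infinite transitive graph is at least diffusive. They used martingales given by equivariant embeddings into a Hilbert space, and our coordinates are embeddings of the kind that they construct. Lee, Peres and Smart \cite{LPS} obtained \eqref{eq:intro1} with $D=1$. From this, the bounds $O(r^{5/2})$ for the occupation time and $O(r^{11/2})$ for the spanning forest were derived in \cite{LPSZ}. As far as we know, these are the best bounds available for general groups. The work closest to ours is that of Hutchcroft \cite{H}, who estimated small ball probabilities by the spectral and isoperimetric profiles. He deduced the conjecture for groups whose spectral profile is slowly varying, and a quantitative form of \eqref{eq:intro2} under further assumptions on the growth and on the profile. Our reduction to a profile is in the same spirit. The new point is Proposition \ref{prop:key}, which provides enough regularity of the profile with no extra assumption. Its proof borrows the $L^2$-flattening argument of Bourgain and Gamburd \cite{BG}, together with theorems of Tao \cite{T08}, Breuillard, Green and Tao \cite{BGT} and Carolino \cite{C}; see \cite{T17} for a related treatment of convolution powers. Tensor squares of equivariant embeddings were used for another purpose in \cite{EO}.

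\ \

Section \ref{sec:ball} contains the small ball estimates and their proofs. In Section \ref{sec:appl} we turn to occupation times, spanning forests and lower rate functions, and finish with examples.

We write $c$ and $C$ for positive constants whose values can change from one occurrence to the next. They never depend on the time, the radius or the vertices involved. The cardinality of a set $A$ is $|A|$. The symbols $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to the counting measure for functions on a graph, and to the Haar measure for functions on a group.

\section{Small ball estimates}\label{sec:ball}

\subsection{Preliminaries}

Let $\Gamma$ be an infinite, connected and vertex-transitive graph of finite degree $\Delta$. We denote by $V$ its vertex set, by $\rho$ the graph distance and by $B(x,r)$ the closed ball with center $x$ and real radius $r\ge0$. Fix $o\in V$.

If $|B(o,r)|$ is bounded by a polynomial, then by the theorems of Gromov and Trofimov there is an integer $d\ge1$ such that
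\begin{equation}\label{eq:growth}
cr^d\le|B(o,r)|\le Cr^d,\quad r\ge1
\end{equation}
(see \cite[Theorem 5.11]{W}). Otherwise we put $d=\infty$. We call $d$ the growth degree of $\Gamma$. The simple random walk is recurrent when $d\le2$.

The graph is amenable if it has finite sets of vertices whose edge boundary is arbitrarily small compared with their size. This is the case when $d<\infty$. The automorphism group of $\Gamma$, with the topology of pointwise convergence, is locally compact and totally disconnected, and the stabilizers of vertices are compact and open.

We work with the following class of jumping kernels.

\begin{assum}\label{assum}
The function $N:V\times V\to[0,1]$ has these three properties.
\begin{enumerate}
\item[{\rm(i)}] There is a closed group $G$ of automorphisms of $\Gamma$, transitive on $V$, such that $N(gx,gy)=N(x,y)$ for all $g\in G$ and $x,y\in V$.
\item[{\rm(ii)}] $\sum_yN(x,y)=\sum_yN(y,x)=1$ for all $x\in V$.
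\item[{\rm(iii)}] There is $\kappa\in(0,1]$ such that $N(x,y)+N(y,x)\ge2\kappa$ whenever $\rho(x,y)=1$.
\end{enumerate}
\end{assum}

Neither symmetry nor a moment condition is required. The simple random walk satisfies Assumption \ref{assum} with $\kappa=1/\Delta$. For random walks on groups, see Example \ref{ex:group}.

Put $Nf(x)=\sum_yN(x,y)f(y)$. Let $X=(X_t)_{t\ge0}$ be the Markov process with generator $L=N-I$ and semigroup $T_t=e^{tL}$, and let $Y=(Y_n)_{n\ge0}$ be the Markov chain with transition matrix $N$. By (ii), $N$ and $T_t$ are contractions on $\ell^1(V)$ and $\ell^2(V)$, and they preserve the $\ell^1$-norm of non-negative functions. For $f\in\ell^2(V)$ we have
$$
\E(f):=-\langle f,Lf\rangle=\frac12\sum_{x,y}N(x,y)(f(x)-f(y))^2
$$
and
\begin{equation}\label{eq:ode}
\frac{\d}{\d t}\|T_tf\|_2^2=-2\E(T_tf).
\end{equation}
The transpose of $N$ also satisfies Assumption \ref{assum}, with the same form $\E$.

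If $\Gamma$ is amenable, then $G$ is unimodular by a theorem of Soardi and Woess \cite{SoW}. In that case we normalize the Haar measure $m(\d g)=\d g$ so that the stabilizer of $o$ has measure one. Each set $\{g:gx=y\}$ is a two-sided translate of this stabilizer. Hence, for non-negative or summable $u$,
\begin{equation}\label{eq:haar}
\int_Gu(gx)\,\d g=\sum_{y\in V}u(y),\quad x\in V.
\end{equation}

\subsection{Small ball estimates via coordinates}

Our main estimate is the following.

\begin{thm}\label{thm:ball}
Suppose that $N$ satisfies Assumption {\rm\ref{assum}}.
\begin{enumerate}
\item[{\rm(1)}] For every real number $D$ with $0<D\le d$, there is $C>0$ such that
$$
\Pp_x(X_t\in B(y,r))\le C\left(\frac r{\sqrt t}\right)^D,\quad x,y\in V,\ r\ge1,\ t>0.
$$
\item[{\rm(2)}] If $d=\infty$, then for every $\varepsilon>0$,
$$
\limsup_{t\to\infty}\sup_{x,y\in V}\Pp_x\big(X_t\in B(y,\varepsilon\sqrt t)\big)\le2\exp\left(-\frac\kappa{8\varepsilon^2}\right).
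$$
\item[{\rm(3)}] If $N$ is symmetric, then {\rm(1)} and {\rm(2)} hold for $Y$ at integer times, with $4\exp(-\kappa/(32\varepsilon^2))$ as the bound in {\rm(2)}.
\end{enumerate}
\end{thm}

The substantial case is that of an amenable graph with $d=\infty$. Until the proof of the theorem, we suppose that $\Gamma$ is amenable.

For $f\in\ell^2(V)$, define $\Phi_f:V\to L^2(G)$ by $\Phi_f(x)(g)=f(gx)$. We regard $x\mapsto f(gx)$ as the $g$th coordinate on $V$. By \eqref{eq:haar}, $\|\Phi_f(x)\|_2=\|f\|_2$. Let
$$
\C=\{f\in\ell^1(V):f\ge0,\ \|f\|_2=1\},
$$
and for $f\in\C$ let
$$
\psi_f(x,y)=\langle\Phi_f(x),\Phi_f(y)\rangle=1-\frac12\|\Phi_f(x)-\Phi_f(y)\|_2^2\in[0,1].
$$

\begin{lem}\label{lem:coord}
For $f\in\C$, $x,y\in V$ and $t\ge0$,
\begin{gather}
\sum_zN(x,z)(1-\psi_f(x,z))=\sum_zN(z,x)(1-\psi_f(x,z))=\E(f),\label{eq:second}\\
1-\psi_f(x,y)\le\kappa^{-1}\E(f)\rho(x,y)^2,\label{eq:lip}\\
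\Ee_x[\psi_f(y,X_t)]=\langle\Phi_f(y),\Phi_{T_tf}(x)\rangle\le\min\big\{\|T_tf\|_2,\ \|f\|_1\|T_tf\|_\infty\big\}.\label{eq:first}
\end{gather}
Moreover, \eqref{eq:first} remains true with $Y_n$ and $N^n$ in place of $X_t$ and $T_t$.
\end{lem}

\begin{proof}
Let $u(x)=\sum_zN(x,z)(f(z)-f(x))^2$. By the invariance of $N$ and \eqref{eq:haar},
$$
\sum_zN(x,z)\|\Phi_f(z)-\Phi_f(x)\|_2^2=\int_Gu(gx)\,\d g=2\E(f).
$$
The same computation applies to the transpose of $N$, which proves \eqref{eq:second}. Adding the two identities and using Assumption \ref{assum} (iii), we get $\|\Phi_f(z)-\Phi_f(x)\|_2^2\le2\E(f)/\kappa$ for adjacent $x$ and $z$. The triangle inequality along a geodesic gives \eqref{eq:lip}.

By invariance again, $\Ee_x[f(gX_t)]=(T_tf)(gx)$. Multiplying by $f(gy)$ and integrating over $G$, we obtain the equality in \eqref{eq:first}. The two bounds follow from the H\"older inequality and \eqref{eq:haar}. The proof for $Y$ is identical.
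\end{proof}

Identity \eqref{eq:second} says that the jumping kernel of $\Phi_f(X)$ has the constant second moment $2\E(f)$. In other words, the martingale part of $\Phi_f(X)$ has predictable quadratic variation $2\E(f)t$. We select the coordinates by means of the profile
$$
W(\lambda)=\inf\{\|f\|_1^2:f\in\C,\ \E(f)\le\lambda\},\quad\lambda>0.
$$
The function $W$ is non-increasing and at least $1$. It is also finite. Indeed, let $f_n\in\C$ be the normalized indicators of finite sets whose ratio of boundary to size tends to zero. Then \eqref{eq:lip}, applied to the kernel of the simple random walk, shows that $\psi_{f_n}(o,z)\to1$ for every $z$. By \eqref{eq:second} and dominated convergence, $\E(f_n)\to0$.

The proof of Theorem \ref{thm:ball} depends on the next property of $W$.

\begin{prop}\label{prop:key}
Suppose that Assumption {\rm\ref{assum}} holds, that $\Gamma$ is amenable and that $d=\infty$. Then
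$$
\lim_{\lambda\to0}\frac{W(4\lambda)}{W(\lambda)}=0.
$$
\end{prop}

This proposition is proved in Subsection \ref{subsec:prod}. We first draw its consequences. For $r\ge1$, put $\lambda_r=\kappa/(2r^2)$ and choose $f_r\in\C$ with
$$
\E(f_r)\le\lambda_r,\qquad\|f_r\|_1^2\le2W(\lambda_r).
$$

\begin{lem}\label{lem:decay}
Under the hypotheses of Proposition {\rm\ref{prop:key}}, for every $D>0$ there is $C>0$ such that
\begin{equation}\label{eq:decay1}
\|T_tf_r\|_2\le C(r/\sqrt t)^D,\quad r\ge1,\ t>0.
\end{equation}
Furthermore, for every $\theta>0$,
\begin{equation}\label{eq:decay2}
\limsup_{r\to\infty}\|T_{\theta r^2}f_r\|_2\le e^{-\kappa\theta/8}.
\end{equation}
\end{lem}

\begin{proof}
We use Nash's argument \cite{N}. Let $u(t)=\|T_tf_r\|_2^2$. We claim that for all $t,\lambda>0$,
\begin{equation}\label{eq:nash}
u(t)\le\max\left\{e^{-2\lambda t},\ \frac{2W(\lambda_r)}{W(\lambda)}\right\}.
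\end{equation}
Suppose that $u(t)>2W(\lambda_r)/W(\lambda)$. Since $u$ is non-increasing, for each $s\le t$ the function $T_sf_r/\sqrt{u(s)}\in\C$ has squared $\ell^1$-norm $\|f_r\|_1^2/u(s)<W(\lambda)$. By the definition of $W$, we must have $\E(T_sf_r)>\lambda u(s)$. Then \eqref{eq:ode} gives $u(t)\le e^{-2\lambda t}$, and the claim follows.

Taking $\lambda=\lambda_r/4$ in \eqref{eq:nash} and using Proposition \ref{prop:key}, we get \eqref{eq:decay2}.

Next choose $\lambda_*\in(0,1]$ such that $W(4\lambda)\le4^{-2D}W(\lambda)$ for $\lambda\le\lambda_*$. Then
\begin{equation}\label{eq:ratio}
\frac{W(\lambda_r)}{W(\lambda)}\le\left(\frac{4\lambda}{\lambda_*\lambda_r}\right)^{2D},\quad0<\lambda\le\lambda_r.
\end{equation}
For $\lambda>\lambda_*\lambda_r$ this holds because the left side is at most $1$. Otherwise, let $k\ge0$ be the largest integer with $4^k\lambda\le\lambda_*\lambda_r$. We have $W(\lambda_r)\le W(4^k\lambda)\le4^{-2Dk}W(\lambda)$, which implies \eqref{eq:ratio}.

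Put $s=\lambda_rt$. If $s\ge1$, then \eqref{eq:nash} and \eqref{eq:ratio} with $\lambda=\lambda_r/\sqrt s$ yield
$$
u(t)\le\max\{e^{-2\sqrt s},Cs^{-D}\}\le Cs^{-D}.
$$
If $s<1$, then $u(t)\le1\le s^{-D}$. This proves \eqref{eq:decay1}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:ball}}]
In (1) we may suppose that $1\le r\le\sqrt t$. We prove (1) and (2) by considering three cases.

{\it Case 1: $\Gamma$ is amenable and $d=\infty$.} The function $\psi_{f_r}(y,\cdot)$ is non-negative, and by \eqref{eq:lip} it is at least $1/2$ on $B(y,r)$. Hence \eqref{eq:first} gives
\begin{equation}\label{eq:case1}
\Pp_x(X_t\in B(y,r))\le2\|T_tf_r\|_2.
\end{equation}
Now (1) follows from \eqref{eq:decay1}, and (2) from \eqref{eq:decay2} with $\theta=\varepsilon^{-2}$.

{\it Case 2: $\Gamma$ is not amenable.} By Cheeger's inequality (see \cite[Theorem 10.3]{W}) and Assumption \ref{assum} (iii), there is $\gamma>0$ such that $\E(f)\ge\gamma\|f\|_2^2$ on $\ell^2(V)$. By \eqref{eq:ode}, for $1\le r\le\sqrt t$,
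\begin{equation}\label{eq:case2}
\Pp_x(X_t\in B(y,r))\le\|T_t\one_{B(y,r)}\|_2\le(\Delta+1)^{r/2}e^{-\gamma t}\le Ce^{-\gamma t/2}.
\end{equation}
This implies (1). The first two inequalities hold for every $r$, so the upper limit in (2) is zero.

{\it Case 3: $d<\infty$.} This case is classical (see \cite{CSC}), and we include the short argument. Let $f\in\C$. By \eqref{eq:haar}, $\sum_z\psi_f(o,z)=\|f\|_1^2$. Together with \eqref{eq:lip} and \eqref{eq:growth}, this gives
$$
\|f\|_1^2\ge\frac12\Big|B\Big(o,\sqrt{\kappa/(2\E(f))}\Big)\Big|\ge c\,\E(f)^{-d/2}.
$$
Put $u(t)=\|T_t\one_{\{z\}}\|_2^2$ and take $f=T_t\one_{\{z\}}/\sqrt{u(t)}$. By \eqref{eq:ode} we get $u'\le-cu^{1+2/d}$, so that
\begin{equation}\label{eq:case3}
\|T_t\one_{\{z\}}\|_2\le Ct^{-d/4}.
\end{equation}
The adjoint semigroup $T_t^*$ obeys the same bound. Therefore
\begin{equation}\label{eq:kernel}
\Pp_x(X_t=z)=\langle T_{t/2}^*\one_{\{x\}},T_{t/2}\one_{\{z\}}\rangle\le Ct^{-d/2}.
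\end{equation}
Summing over $z\in B(y,r)$ proves (1).

It remains to prove (3). Let $N$ be symmetric, let $f\in\ell^2(V)$ be non-negative, and let $\xi$ be a Poisson variable with mean $n/2$. The probability that $\xi$ is even and at most $2n$ is at least $1/2-1/4$. All the numbers $\langle f,N^kf\rangle$ are non-negative, and $\langle f,N^{2j}f\rangle=\|N^jf\|_2^2$ is non-increasing in $j$. Hence
$$
\|T_{n/4}f\|_2^2=\Ee\big[\langle f,N^\xi f\rangle\big]\ge\frac14\|N^nf\|_2^2.
$$
In Case 1 it follows, as in \eqref{eq:case1}, that $\Pp_x(Y_n\in B(y,r))\le4\|T_{n/4}f_r\|_2$, and Lemma \ref{lem:decay} applies. In Case 2 the same probability is at most $2\|T_{n/4}\one_{B(y,r)}\|_2$. In Case 3, \eqref{eq:case3} gives $\|N^n\one_{\{z\}}\|_2\le Cn^{-d/4}$, and thus $\Pp_x(Y_n=z)\le Cn^{-d/2}$ as in \eqref{eq:kernel}.
\end{proof}

\subsection{Products of coordinates}\label{subsec:prod}

In this subsection $\Gamma$ is amenable, and we prove Proposition \ref{prop:key}. For functions on $G$ we write
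$$
\check F(g)=F(g^{-1}),\qquad F_1*F_2(g)=\int_GF_1(h)F_2(h^{-1}g)\,\d h.
$$
Since $G$ is unimodular, $\|\check F\|_p=\|F\|_p$, and Young's inequality holds in both forms:
\begin{equation}\label{eq:young}
\|F_1*F_2\|_2\le\min\big\{\|F_1\|_1\|F_2\|_2,\ \|F_1\|_2\|F_2\|_1\big\}.
\end{equation}

We begin with the action of the generator on a product of two coordinates.

\begin{lem}\label{lem:prod}
Let $f\in\C$ and $F=\Phi_f(o)$. For $g\in G$, put $q_g(x)=f(x)f(gx)$. Then
$$
\int_G\|q_g\|_2^2\,\d g=1,\qquad\int_G\E(q_g)\,\d g\le2\E(f),\qquad\int_G\|q_g\|_1^2\,\d g=\|F*\check F\|_2^2.
$$
\end{lem}

\begin{proof}
The first identity is immediate from \eqref{eq:haar}. Since $\E(q_g)=\|q_g\|_2^2-\langle q_g,Nq_g\rangle$, we have
\begin{align*}
\int_G\E(q_g)\,\d g
&=1-\sum_{x,y}N(x,y)f(x)f(y)\psi_f(x,y)\\
&=\E(f)+\sum_{x,y}N(x,y)f(x)f(y)(1-\psi_f(x,y))\\
&\le\E(f)+\sum_{x,y}N(x,y)\frac{f(x)^2+f(y)^2}2(1-\psi_f(x,y)).
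\end{align*}
By \eqref{eq:second}, the last sum equals $\E(f)$. Finally, \eqref{eq:haar} shows that
$$
\|q_g\|_1=\int_GF(h)F(gh)\,\d h=F*\check F(g),
$$
which gives the third assertion.
\end{proof}

By \eqref{eq:young}, $\|F*\check F\|_2\le\|f\|_1$. We need to improve this bound by an arbitrarily large factor when $\E(f)$ is small.

A subset $H$ of a group is a $K$-approximate subgroup if it is symmetric, contains the identity, and $H^2$ is covered by at most $K$ left translates of $H$. We use the following three results. In each of them $K'$ depends on $K$ only.

\begin{enumerate}
\item[(A)] (Tao \cite[Theorem 5.4]{T08}.) Let $A$ be a non-empty open precompact subset of a unimodular locally compact group with Haar measure $m$. Suppose that $\|\one_A*\one_{A^{-1}}\|_2^2\ge m(A)^3/K$. Then there are an open precompact $K'$-approximate subgroup $H$ and an element $b$ such that $m(H)\le K'm(A)$ and $m(A\cap bH)\ge m(A)/K'$.
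\item[(B)] (Breuillard, Green and Tao \cite[Theorem 1.6]{BGT}.) A finite $K$-approximate subgroup of any group is covered by at most $K'$ left cosets of a subgroup which has a finite normal subgroup with nilpotent quotient.
\item[(C)] (Carolino \cite[Theorem 1.9]{C}; see also \cite{TT}.) An open precompact $K$-approximate subgroup of a locally compact group is covered by at most $K'$ left cosets of a subgroup $G_0$ which has a compact normal subgroup $U_0$ such that $G_0/U_0$ is a Lie group.
\end{enumerate}

Result (C) is not needed when $G$ is discrete, in particular for random walks on groups. We combine (B) and (C) as Tessera and Tointon do in \cite{TT}.

\begin{lem}\label{lem:structure}
Let $H$ be an open precompact $K$-approximate subgroup of $G$. Then there are an open subgroup $G_1$ of $G$ and a compact open normal subgroup $U_1$ of $G_1$ such that $G_1/U_1$ is nilpotent and $H^2$ is covered by at most $K''$ right cosets of $G_1$. Here $K''$ depends on $K$ only.
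\end{lem}

\begin{proof}
Take $G_0$ and $U_0$ from (C). The subgroup $G_0$ is locally compact, hence closed. It is open because finitely many of its cosets cover a non-empty open set. The Lie group $G_0/U_0$ is a quotient of a totally disconnected locally compact group. It is therefore discrete, and $U_0$ is open.

Put $H_0=H^2\cap G_0$. If $h\in gH\cap g'G_0$, then $gH\cap g'G_0\subset hH_0$. Consequently $H$ is covered by at most $K'$ left translates of $H_0$. For the same reason $H_0^2\subset H^4\cap G_0$ is covered by at most $K^3$ translates of $H_0$ by elements of $G_0$. Thus the image of $H_0$ in $G_0/U_0$ is a finite $K^3$-approximate subgroup.

Apply (B) to this image, and let $G_1$ and $U_1$ be the preimages of the two subgroups obtained. Then $H_0$, and with it $H$ and $H^2$, is covered by a number of left cosets of $G_1$ which is bounded in terms of $K$. Since $H^2$ is symmetric, taking inverses gives a cover by right cosets.
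\end{proof}

\begin{lem}\label{lem:flat}
Suppose that $d=\infty$. For every $\varepsilon\in(0,1)$ there is $\delta>0$, depending only on $\varepsilon$ and $\kappa$, with the following property. If $f\in\C$ and $\E(f)\le\delta$, then $F=\Phi_f(o)$ satisfies
$$
\|F*\check F\|_2\le\varepsilon\|f\|_1.
$$
\end{lem}

\begin{proof}
Let $f\in\C$ and $a=\|f\|_1$, so that $\|F\|_1=a$ and $\|F\|_2=1$. Suppose that $\|F*\check F\|_2>\varepsilon a$. We show that $\Gamma$ has polynomial growth if $\E(f)$ is small enough. The constants $K$, $c_1$, $c_2$ and $J$ below depend on $\varepsilon$ only.

{\it Step 1: $F$ charges a translate of an approximate subgroup.} Put $\eta=\varepsilon^2/64$ and
$$
A=\left\{g\in G:\frac\eta a\le F(g)\le\frac1{\eta a}\right\}.
$$
Since $f\in\ell^1(V)$, the set $A$ is a finite union of cosets of the stabilizer of $o$, and so it is compact and open. Write $F=F_0+F_1+F_2$, where
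$$
F_0=F\one_{\{F<\eta/a\}},\qquad F_1=F\one_A,\qquad F_2=F\one_{\{F>1/(\eta a)\}}.
$$
Then $\|F_0\|_2\le\sqrt\eta$ and $\|F_2\|_1\le\eta a$. By \eqref{eq:young},
\begin{align*}
\|F*\check F-F_1*\check F_1\|_2
&\le\|(F_0+F_2)*\check F\|_2+\|F_1*(\check F_0+\check F_2)\|_2\\
&\le2(\sqrt\eta+\eta)a\le\varepsilon a/2.
\end{align*}
As $0\le F_1\le(\eta a)^{-1}\one_A$, it follows that
$$
m(A)^{3/2}\ge\|\one_A*\one_{A^{-1}}\|_2\ge\varepsilon\eta^2a^3/2.
$$
We also have $m(A)\le a^2/\eta$ by the Markov inequality. Hence $m(A)$ is comparable to $a^2$, and the hypothesis of (A) holds, with constants depending on $\varepsilon$ only. Recalling that $F\ge\eta/a$ on $A$, we obtain an open precompact $K$-approximate subgroup $H$ and $b\in G$ such that
\begin{equation}\label{eq:charge}
\int_{bH}F\,\d m\ge c_1a,\qquad m(H)^{1/2}\le c_2a.
\end{equation}
Let $G_1$, $U_1$ and $K''$ be given by Lemma \ref{lem:structure}. Fix an integer $J\ge2K''/c_1$, and define $\delta$ by
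$$
c_2J\sqrt{2\delta/\kappa}=c_1/2.
$$
From now on we suppose that $\E(f)\le\delta$.

{\it Step 2: $G_1$ has finite index.} Let $S=\{g\in G:\rho(o,go)\le1\}$. This set is compact and symmetric, and contains the identity. By transitivity and induction, $S^j=\{g:\rho(o,go)\le j\}$ for $j\ge1$. In particular $G=\bigcup_jS^j$ and $m(S^j)=|B(o,j)|$.

Let $s\in S^J$. Since $F(gs)=\Phi_f(so)(g)$, the Cauchy--Schwarz inequality, \eqref{eq:lip} and \eqref{eq:charge} give
$$
\int_{bHs}F\,\d m=\int_{bH}F(gs)\,\d g\ge c_1a-c_2a\,\|\Phi_f(so)-\Phi_f(o)\|_2\ge\frac{c_1a}2.
$$
The total integral of $F$ is $a$. Therefore at most $2/c_1$ of the sets $Hs$ with $s\in S^J$ can be pairwise disjoint. If $Hs_1,\dots,Hs_k$ is a maximal disjoint family, then $S^J\subset\bigcup_iH^2s_i$. So $G_1S^J$ consists of at most $J$ right cosets of $G_1$.

It follows that the $J$ inclusions $G_1\subset G_1S\subset\dots\subset G_1S^J$ are not all strict. If $G_1S^j=G_1S^{j+1}$, then this set is stable under right multiplication by $S$, and so equals $G$. Thus $G_1$ has index at most $J$.

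{\it Step 3: $\Gamma$ has polynomial growth.} Let $R$ be a set of representatives of the right cosets of $G_1$ which contains the identity. The set $\Sigma=G_1\cap RSR^{-1}$ is compact, and $RS\subset\Sigma R$. Hence $S^n\subset\Sigma^nR$ for all $n\ge1$. If $\pi:G_1\to G_1/U_1$ denotes the projection, then
$$
|B(o,n)|=m(S^n)\le|R|\,m(U_1)\,|\pi(\Sigma)^n|.
$$
Here $\pi(\Sigma)$ is a finite subset of a nilpotent group, so the right side is bounded by a polynomial in $n$. This contradicts $d=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:key}}]
Let $\varepsilon\in(0,1)$, take $\delta$ from Lemma \ref{lem:flat}, and let $0<\lambda\le\delta$. Let $f\in\C$ satisfy $\E(f)\le\lambda$. By Lemmas \ref{lem:prod} and \ref{lem:flat},
$$
\int_G\left(\frac{\E(q_g)}{4\lambda}+\frac{\|q_g\|_1^2}{4\varepsilon^2\|f\|_1^2}\right)\d g\le\frac12+\frac14<\int_G\|q_g\|_2^2\,\d g.
$$
Hence there is $g\in G$ for which the integrand on the left is strictly less than $\|q_g\|_2^2$. In particular $q_g\ne0$, and $q=q_g/\|q_g\|_2\in\C$ satisfies
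$$
\E(q)\le4\lambda,\qquad\|q\|_1^2\le4\varepsilon^2\|f\|_1^2.
$$
Taking the infimum over $f$, we get $W(4\lambda)\le4\varepsilon^2W(\lambda)$. Since $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\begin{rem}\rm
Let $\Lambda(v)$ be the infimum of $\E(f)$ over all $f\in\C$ supported on at most $v$ vertices; this is the spectral profile. Under the hypotheses of Proposition \ref{prop:key},
\begin{equation}\label{eq:profile}
\limsup_{v\to\infty}\frac{\Lambda(v)}{\Lambda(Mv)}\le16\quad\text{for every }M\ge1.
\end{equation}
Indeed, if $f\in\C$ and $a=\|f\|_1$, then $(f-1/(4a))_+$ is supported on at most $4a^2$ vertices and has squared $\ell^2$-norm at least $1/2$. Thus $\Lambda(4a^2)\le2\E(f)$. For $\lambda=2\Lambda(Mv)$ we have $W(\lambda)\le Mv$ by the Cauchy--Schwarz inequality. So $W(4\lambda)<v/4$ for large $v$, and then $\Lambda(v)\le8\lambda$.

Hutchcroft \cite{H} conjectured that, for groups, the ratio in \eqref{eq:profile} tends to $1$. We do not decide this; a bound independent of $M$ is enough for our purposes. Note also that we use (B) and (C) without explicit constants, so our proof gives no rate of convergence in Theorem \ref{thm:ball} (2).
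\end{rem}

\section{Occupation times and lower rate functions}\label{sec:appl}

\subsection{Application: occupation times and spanning forests}

The next theorem contains the conjecture of \cite{LPSZ}, because a transient transitive graph has $d\ge3$.

\begin{thm}\label{thm:occ}
Suppose that Assumption {\rm\ref{assum}} holds and that $3\le d\le\infty$. Let
$$
\ell(y,r)=\int_0^\infty\one_{B(y,r)}(X_t)\,\d t.
$$
Then there is $C_0>0$ such that for all $x,y\in V$ and $r\ge1$,
$$
\sum_{n=0}^\infty\Pp_x(Y_n\in B(y,r))=\Ee_x[\ell(y,r)]\le C_0r^2
\quad\text{and}\quad
\Ee_x\left[\exp\left(\frac{\ell(y,r)}{2C_0r^2}\right)\right]\le2.
$$
\end{thm}

\begin{proof}
The equality holds because $\int_0^\infty e^{-t}t^n/n!\,\d t=1$ for all $n$. By Theorem \ref{thm:ball} (1) with $D=3$,
$$
\Ee_x[\ell(y,r)]\le r^2+Cr^3\int_{r^2}^\infty t^{-3/2}\,\d t\le C_0r^2.
$$
This bound is uniform in $x$. Ordering the $k$ time variables and applying the Markov property, we get $\Ee_x[\ell(y,r)^k]\le k!\,(C_0r^2)^k$. Summing over $k$ gives the exponential moment.
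\end{proof}

The wired spanning forest of $\Gamma$ is the weak limit of the uniform spanning trees of finite subgraphs exhausting $\Gamma$, each with its exterior contracted to one vertex (see \cite{BLPS}). Let ${\mathcal T}_o$ be the vertex set of the tree containing $o$.

\begin{thm}\label{thm:wsf}
For every infinite, connected and locally finite transitive graph there is $C>0$ such that
$$
\Ee\big[|{\mathcal T}_o\cap B(o,r)|\big]\le Cr^4,\quad r\ge1.
$$
\end{thm}

\begin{proof}
If $d\le4$, this is clear from \eqref{eq:growth}. Let $d\ge5$, and let $N$ be the kernel of the simple random walk. We reduce the assertion to a small ball estimate as in \cite{LPSZ}.

By Wilson's method rooted at infinity \cite[Theorem 5.1]{BLPS}, $\Pp(z\in{\mathcal T}_o)$ is the probability that a walk started at $z$ hits the loop-erasure of an independent walk started at $o$. It is thus at most the expected number of intersections of the two walks. By the symmetry of $N$, this number equals
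$$
\sum_{w\in V}\int_0^\infty\!\!\int_0^\infty\Pp_o(X_s=w)\Pp_z(X_{s'}=w)\,\d s\,\d s'=\int_0^\infty t\,\Pp_o(X_t=z)\,\d t.
$$
Summing over $z\in B(o,r)$ and using Theorem \ref{thm:ball} (1) with $D=5$, we obtain
$$
\Ee\big[|{\mathcal T}_o\cap B(o,r)|\big]\le r^4+Cr^5\int_{r^2}^\infty t^{-3/2}\,\d t\le Cr^4,
$$
as required.
\end{proof}

\subsection{Application: lower rate functions}

To pass from fixed times to sample paths, one usually argues that a process which hits a ball of radius $r$ stays near it for a time of order $r^2$. This fails for superdiffusive walks. It remains true in the coordinates $\Phi_f$, however, and this provides a suitable supermartingale.

\begin{thm}\label{thm:rate}
Suppose that Assumption {\rm\ref{assum}} holds, that $N$ is symmetric, and that
$$
\sigma^2:=\sum_zN(o,z)\rho(o,z)^2<\infty.
$$
Let $D$ be a real number with $2<D\le d$.
\begin{enumerate}
\item[{\rm(1)}] There is $C>0$ such that for all $x,y\in V$, $r\ge1$ and $t>0$,
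$$
\Pp_x\big(X_s\in B(y,r)\text{ for some }s\ge t\big)\le C\left(\frac r{\sqrt t}\right)^{D-2}.
$$
\item[{\rm(2)}] If $\varphi:[1,\infty)\to(0,\infty)$ is non-increasing and $\int_1^\infty\varphi(t)^{D-2}\,\d t/t<\infty$, then
$$
\Pp_o\left(\lim_{t\to\infty}\frac{\rho(o,X_t)}{\sqrt t\,\varphi(t)}=\infty\right)=1.
$$
\end{enumerate}
\end{thm}

\begin{proof}
(1) We may suppose that $t\ge r^2$. Let $w\ge0$ be a bounded function such that $h=\int_0^\infty T_sw\,\d s$ is bounded. By the Markov property, $h(X_t)+\int_0^tw(X_s)\,\d s$ is a martingale. So $h(X)$ is a non-negative supermartingale, and the maximal inequality gives
\begin{equation}\label{eq:super}
\Big(\min_{B(y,r)}h\Big)\,\Pp_x\big(X_s\in B(y,r)\text{ for some }s\ge t\big)\le\int_t^\infty T_sw(x)\,\d s.
\end{equation}
If $\Gamma$ is not amenable, take $w=\one_{B(y,r)}$. Then $h\ge1$ on $B(y,r)$, and the assertion follows from \eqref{eq:case2}.

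Let $\Gamma$ be amenable. We claim that there is $f\in\C$ with $\E(f)\le\lambda_r$ such that $w=\psi_f(y,\cdot)$ satisfies
\begin{equation}\label{eq:w}
\|T_sw\|_\infty\le C(r/\sqrt s)^D,\quad s\ge r^2.
\end{equation}
If $d=\infty$, take $f=f_r$ and use \eqref{eq:first} and \eqref{eq:decay1}. If $d<\infty$, let $u=(R-\rho(o,\cdot))_+$ with $R\ge2$. Then
$$
\E(u)\le\sigma^2|B(o,R)|,\qquad\|u\|_2^2\ge\frac{R^2}4|B(o,R/2)|,\qquad\|u\|_1^2\le|B(o,R)|\,\|u\|_2^2.
$$
By \eqref{eq:growth}, if $R$ is a large constant multiple of $r$, then $f=u/\|u\|_2$ satisfies $\E(f)\le\lambda_r$ and $\|f\|_1^2\le Cr^d$. Now \eqref{eq:first} and \eqref{eq:kernel} give $\|T_sw\|_\infty\le Cr^ds^{-d/2}$. This proves the claim.

As $D>2$ and $w\le1$, the corresponding function $h$ is bounded. Since $L$ is self-adjoint and $(1-e^{-v})^2\le v$ for $v\ge0$, the spectral theorem yields $\|T_sf-f\|_2^2\le s\E(f)$. This is at most $1/16$ when $s\le r^2/8$. For such $s$ and $z\in B(y,r)$, we get from \eqref{eq:first} and \eqref{eq:lip} that
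$$
T_sw(z)=\psi_f(y,z)+\langle\Phi_f(y),\Phi_{T_sf-f}(z)\rangle\ge\frac12-\frac14.
$$
Thus $h\ge r^2/32$ on $B(y,r)$. Inserting this bound and \eqref{eq:w} into \eqref{eq:super} proves (1).

(2) Fix $M\ge1$, and put $r_n=\max\{1,M2^{(n+1)/2}\varphi(2^n)\}$. By (1),
\begin{align*}
&\Pp_o\big(\rho(o,X_s)\le M\sqrt s\,\varphi(s)\text{ for some }s\in[2^n,2^{n+1}]\big)\\
&\qquad\le C(2^{-n/2}r_n)^{D-2}\le C\big(2^{-n(D-2)/2}+M^{D-2}\varphi(2^n)^{D-2}\big).
\end{align*}
The right side is summable in $n$ by the condition on $\varphi$. By the Borel--Cantelli lemma, the lower limit of the ratio in (2) is almost surely at least $M$. It remains to let $M\to\infty$.
\end{proof}

In particular, for every $\varepsilon>0$, the simple random walk on a transient transitive graph almost surely satisfies $\rho(o,X_t)\ge\sqrt t/(\log t)^{1+\varepsilon}$ for all large $t$. If $d=\infty$, the exponent $1+\varepsilon$ can be replaced by $\varepsilon$.

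\subsection{Examples}

\begin{exam}\label{ex:group}\rm
Let $G$ be an infinite finitely generated group, and let $\mu$ be a probability measure whose support generates $G$ as a group. Choose a finite symmetric generating set inside the union of the support and its inverse, and let $\Gamma$ be the corresponding Cayley graph. Then $N(x,y)=\mu(x^{-1}y)$ satisfies Assumption \ref{assum}, with $G$ acting by left multiplication. Any two word metrics on $G$ are comparable. Hence, if $G$ has growth degree at least $3$, Theorem \ref{thm:occ} shows that
$$
\sum_{n=0}^\infty\mu^{*n}(B(y,r))\le Cr^2,\quad y\in G,\ r\ge1,
$$
for the balls of any word metric. The conjecture of \cite{LPSZ} is the case in which $\mu$ is symmetric and finitely supported.
\end{exam}

\begin{exam}\rm
For the simple random walk on $\Z^d$, the local limit theorem shows that the exponents in Theorem \ref{thm:ball} (1) and Theorem \ref{thm:occ} are optimal. The integral test in Theorem \ref{thm:rate} with $D=d$ is sharp by \cite{DE}. The wired spanning forest of $\Z^4$ is a single tree (see \cite{BLPS}), so the exponent in Theorem \ref{thm:wsf} is optimal as well.
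\end{exam}

\begin{exam}\rm
Consider the simple random walk on the lamplighter group $(\Z/2\Z)\wr\Z$, whose generators move the lamplighter by one step or switch the current lamp. Here $d=\infty$. As long as the lamplighter has stayed in $[-k,k]$, the distance from the identity is at most $7k+1$. Donsker's theorem and the small deviation estimate for Brownian motion therefore give
$$
\liminf_{t\to\infty}\Pp_o\big(X_t\in B(o,\varepsilon\sqrt t)\big)\ge c\exp(-C/\varepsilon^2),\quad0<\varepsilon\le1.
$$
So the order $\varepsilon^{-2}$ in Theorem \ref{thm:ball} (2) cannot be improved. For the same reason $\Ee_o[\ell(o,r)]\ge cr^2$, and Theorem \ref{thm:occ} is sharp even among groups of exponential growth.
\end{exam}

\begin{thebibliography}{99}

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Uniform spanning forests, {\it Ann. Probab.} {\bf 29} (2001), 1--65.

\bibitem{BG} J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $SL_2({\mathbb F}_p)$, {\it Ann. of Math.} {\bf 167} (2008), 625--642.

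\bibitem{BGT} E. Breuillard, B. Green and T. Tao, The structure of approximate groups, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 116} (2012), 115--221.

\bibitem{C} P. K. Carolino, {\it The Structure of Locally Compact Approximate Groups}, Ph.D. thesis, University of California, Los Angeles, 2015.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, {\it Rev. Mat. Iberoamericana} {\bf 9} (1993), 293--314.

\bibitem{DE} A. Dvoretzky and P. Erd\H os, Some problems on random walk in space, in {\it Proc. Second Berkeley Symposium on Mathematical Statistics and Probability}, 1951, 353--367.

\bibitem{EO} A. Erschler and N. Ozawa, Finite-dimensional representations constructed from random walks, {\it Comment. Math. Helv.} {\bf 93} (2018), 555--586.

\bibitem{H} T. Hutchcroft, Small-ball estimates for random walks on groups, arXiv preprint, 2024.

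\bibitem{LP} J. R. Lee and Y. Peres, Harmonic maps on amenable graphs and a diffusive lower bound for random walks, {\it Ann. Probab.} {\bf 41} (2013), 3392--3419.

\bibitem{LPS} J. R. Lee, Y. Peres and C. K. Smart, A Gaussian upper bound for martingale small-ball probabilities, {\it Ann. Probab.} {\bf 44} (2016), 4184--4197.

\bibitem{LPSZ} R. Lyons, Y. Peres, X. Sun and T. Zheng, Occupation measure of random walks and wired spanning forests in balls of Cayley graphs, {\it Ann. Fac. Sci. Toulouse Math.} {\bf 29} (2020), 97--109.

\bibitem{N} J. Nash, Continuity of solutions of parabolic and elliptic equations, {\it Amer. J. Math.} {\bf 80} (1958), 931--954.

\bibitem{SW} Y. Shiozawa and J. Wang, Martingale nature and laws of the iterated logarithm for Markov processes of pure-jump type, arXiv preprint, 2019.

\bibitem{SoW} P. M. Soardi and W. Woess, Amenability, unimodularity, and the spectral radius of random walks on infinite graphs, {\it Math. Z.} {\bf 205} (1990), 471--486.

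\bibitem{T08} T. Tao, Product set estimates for non-commutative groups, {\it Combinatorica} {\bf 28} (2008), 547--594.

\bibitem{T17} T. Tao, Inverse theorems for sets and measures of polynomial growth, {\it Q. J. Math.} {\bf 68} (2017), 13--57.

\bibitem{TT} R. Tessera and M. Tointon, A finitary structure theorem for vertex-transitive graphs of polynomial growth, {\it Combinatorica} {\bf 41} (2021), 263--298.

\bibitem{W} W. Woess, {\it Random Walks on Infinite Graphs and Groups}, Cambridge University Press, Cambridge, 2000.

\end{thebibliography}
\end{document}
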